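# Low-Degree Threshold Functions Cannot Detect Planted Cliques

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that no polynomial threshold function of degree $d$ distinguishes the random graph $G(n,1/2)$ from a random graph with a planted $k$-clique with advantage greater than $\epsilon$, whenever $k\le\sqrt n\,(d\log n/\epsilon)^{-O(\sqrt d)}$. For $k=n^{1/2-\Omega(1)}$ this rules out every degree up to $\Omega((\log n/\log\log n)^2)$. This is optimal up to the $\log\log n$ factors, since degree $O(\log^2 n)$ suffices. Earlier low-degree lower bounds for planted clique control the mean and variance of a polynomial, but not its sign.

The proof uses local sandwiching polynomials and a head–tail decomposition, which loosely resemble those that Diakonikolas, Gopalan, Jaiswal, Servedio and Viola used to fool halfspaces. It also uses the recently established Gotsman–Linial bound on average sensitivity.

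# 1 Introduction

In the *planted clique problem* [Jer92, Kuč95] one is given a graph on $n$ vertices and must decide which of two distributions produced it. The null distribution $\mathcal U$ is $G(n,1/2)$. The planted distribution $\mathcal P_k$ draws a graph from $\mathcal U$, picks a uniformly random set $S$ of $k$ vertices, and adds all edges inside $S$. The two can be told apart once $k\ge3\log n$, but polynomial-time algorithms are known only for $k=\Omega(\sqrt n)$ [AKS98]. The conjecture that smaller cliques are hard to detect is a basic assumption of average-case complexity. It is supported by lower bounds for Markov chains [Jer92], statistical queries [FGR+17], sum-of-squares [BHK+19] and the low-degree likelihood ratio [Hop18].

In this paper we give a lower bound for the most direct test based on a low-degree polynomial: evaluate it and compare the result with a threshold. We identify a graph with a point of $\{-1,+1\}^N$, where $N=\binom n2$ and $+1$ marks an edge.

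**Definition 1.1.** A *polynomial threshold function* (PTF) of degree $d$ is a function $f=\mathrm{sign}(p)$ on $\{-1,+1\}^N$, where $p$ is a real polynomial of degree at most $d$. Its *advantage* on a distribution $\mathcal P$ is $|\Pr_{\mathcal P}[f=1]-\Pr_{\mathcal U}[f=1]|$.

No symmetry of $p$ and no bound on its coefficients is assumed.

**Theorem 1.2** (Main). There is an absolute constant $C$ with the following property. Let $n\ge2$, $d\ge1$ and $0<\epsilon\le1/2$. Every PTF of degree $d$ has advantage at most $\epsilon$ on $\mathcal P_k$, provided
$$k\le\sqrt n\cdot\left(\frac{d\log n}{\epsilon}\right)^{-C\sqrt d}.$$
The same holds if $\mathcal P_k$ is conditioned on a prescribed vertex lying in the clique.

For $k\le n^{1/2-\alpha}$ and $\epsilon=1/\log n$, the theorem covers all
$$d\le c\left(\frac{\alpha\log n}{\log\log n}\right)^2,$$
where $c>0$ is an absolute constant. Conversely, the number of cliques of size $\lceil3\log n\rceil$ is a polynomial of degree $O(\log^2n)$, and thresholding it gives advantage $1-o(1)$ for $k\ge\lceil3\log n\rceil$. The degree needed in this range of $k$ is therefore $(\log n)^{2-o(1)}$.

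Theorem 1.2 follows from a statement about arbitrary planted sets. Put
$$K(d,N,\epsilon):=\left(\frac{2d\log(2N)}{\epsilon}\right)^{C_0},$$
where $C_0$ is a sufficiently large absolute constant.

**Theorem 1.3** (Planted sets). Let $f$ be a PTF of degree $d\geq 1$ on $\{-1,+1\}^N$, let $0<\epsilon<1$, and let $K=K(d,N,\epsilon)$. Let $x$ be uniform, and let $F\subseteq[N]$ be any random set independent of $x$. The probability that $f(x)$ can be changed by altering coordinates in $F$ is at most
$$\epsilon+\Bigg(\sum_{1\le|H|\le d}K^{|H|}\Pr[H\subseteq F]^2\Bigg)^{1/2}.$$

If the planted distribution sets the coordinates in $F$ to $+1$, then the numbers $\Pr[H\subseteq F]$ are the Fourier coefficients of its likelihood ratio. So Theorem 1.3 turns the usual low-degree calculation into a PTF lower bound at the same degree, at the price of a factor $K$ per level. In Section 5.3 we apply our results to spectral tests and to planted dense subgraphs.

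**Background and comparison with previous lower bounds.** The low-degree method [Hop18, KWB19] shows that for $k\le n^{1/2-\alpha}$ and every polynomial $p$ of degree $o(\log^2n)$, the expectations of $p$ under $\mathcal P_k$ and $\mathcal U$ differ by $o(1)$ standard deviations under $\mathcal U$. This does not constrain $\mathrm{sign}(p)$, which may be decided at a scale far below the standard deviation. Ruling out thresholded polynomials is a known open problem in the area; see Wein's survey [Wei25] and [DKLP25].

Diakonikolas, Kane, Liu and Pittas [DKLP25] proved PTF lower bounds for non-Gaussian component analysis, where the input consists of independent samples and the null distribution is Gaussian. Hsieh, Kane, Kothari, Li, Mohanty and Tiegel [HKK+26] showed that low-degree bounds rule out certain symmetric statistics and constant-size subgraph counts after noise is added. Neither work covers arbitrary PTFs on graphs. To our knowledge, no lower bound for planted clique was known against PTFs of degree $\Theta(\log n)$, which is the degree needed to simulate spectral algorithms.

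**Other related results.** Diakonikolas et al. [DGJ+09] proved that bounded independence fools halfspaces. Their proof uses Bazzi's sandwiching polynomials [Baz09] and Servedio's head–tail decomposition [Ser07].

In Gaussian space, the derivatives of a low-degree polynomial at a typical point are controlled by its value there [Kan11, OST20, KM22]. Our Theorem 3.3 is a Boolean counterpart of this fact. The closest earlier Boolean statement we know is the restriction lemma of Kabanets, Kane and Lu [KKL17], whose losses are at least exponential in $d$. We obtain polynomial losses by using OpenAI's proof of the asymptotic Gotsman–Linial conjecture [OAI26] as a black box. It is the only non-classical result on which our proofs depend.

## 1.1 Techniques

In [DGJ+09], a halfspace is trapped between two polynomials whose expectations are close, and matching moments then give the result. The degree of these polynomials is much larger than that of the halfspace. We cannot afford a large increase, because the moments of $\mathcal P_k$ stop resembling those of $\mathcal U$ at degree about $\log^2n$. Instead we build a separate sandwich around each typical input. The proof has three steps.

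**Step 1: Sandwiching around a point.** Fix $x$, and let $z\in\{0,1\}^N$ indicate which coordinates are flipped. For most $x$ we trap the resulting value of $f$ between $f(x)-2u(z)$ and $f(x)+2u(z)$. Here $u$ has degree $d$, nonnegative coefficients, no constant term, and small weighted norm. Taking the expectation of $u$ over the planted set gives Theorem 1.3.

**Step 2: Separating a head from a tail.** The natural choice of $u$ is the Taylor expansion of $p$ at $x$, with absolute values, divided by $|p(x)|$. On the cube some of these ratios can be arbitrarily large. We therefore split the terms into two parts, which loosely resemble those in [DGJ+09]. The *head* is a sparse family of sets, and the planted set is unlikely to contain any of them. The *tail* has small norm relative to $p(x)$, so low-degree moments show that it is unlikely to change the sign. A linear program takes the place of the critical index. It is analyzed by a second-moment argument of the kind used for spread families [Tal10, FKNP21].

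**Step 3: Bounding derivatives on a random set.** The split requires that the Taylor coefficients supported on a random set of coordinates be dominated by $p(x)$. The Gotsman–Linial bound says that the *sign* of a polynomial is stable under noise. We deduce successively that its value is stable up to a small relative error, that its gradient on a random set is small, and that all of its higher derivatives there are small.

**Organization.** Section 3 constructs the sandwiching polynomials, assuming the derivative bound. Section 4 proves that bound. Section 5 derives Theorems 1.2 and 1.3 and two consequences.

# 2 Preliminaries

We set $\mathrm{sign}(0)=1$ and take $\log$ to base 2. Throughout, $d\ge1$ and polynomials are multilinear. Unless it is fixed, $x$ is uniform on the cube. For $W\subseteq[N]$, the point $x\oplus W$ is $x$ with the coordinates in $W$ flipped, and $x\oplus i$ means $x\oplus\{i\}$. We write $T\sim q$ when $T$ contains each coordinate independently with probability $q$.

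For a function $g$ on the cube, let $\partial_ig=(g|_{x_i=1}-g|_{x_i=-1})/2$ and $\partial_H=\prod_{i\in H}\partial_i$. Note that $\partial_ig$ does not depend on $x_i$. Taylor's formula gives
$$|p(x\oplus W)-p(x)|\le\sum_{\emptyset\ne H\subseteq W}2^{|H|}|\partial_Hp(x)|.\tag{1}$$

A *polynomial map* of degree $d$ is a vector $P$ of polynomials of degree at most $d$. We write $\nabla_TP=(\partial_iP)_{i\in T}$, which is again such a map. The norm $\|\cdot\|$ is Euclidean.

The influence of coordinate $i$ on a Boolean function $f$ is $\mathrm{Inf}_i(f)=\Pr[f(x)\ne f(x\oplus i)]$.

**Theorem 2.1** (Gotsman–Linial bound [OAI26]). *Every PTF $f$ of degree $d$ on $\{-1,+1\}^m$ satisfies $\sum_i\mathrm{Inf}_i(f)\le8d\sqrt m$.*

The theorem is stated in [OAI26] for $d\le m$, and it is trivial for $d>m$.

**Corollary 2.2.** *Every PTF $f$ of degree $d$ on at most $N$ variables satisfies*
$$\Big(\sum_i\mathrm{Inf}_i(f)^2\Big)^{1/2}\le8d\sqrt{1+\ln N}.$$

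*Proof.* Fix all but the $m$ most influential variables, apply Theorem 2.1, and average. This shows that the $m$-th largest influence is at most $8d/\sqrt m$. Now sum the squares. □

We also use the Paley–Zygmund inequality: a nonnegative random variable $Y$ with positive mean satisfies $\Pr[Y\ge\mathbf E[Y]/2]\ge\mathbf E[Y]^2/(4\mathbf E[Y^2])$.

# 3 Sandwiching a threshold function around a point

For $z\in\{0,1\}^N$ write $z_H=\prod_{i\in H}z_i$, and let $\mathbf 1_W$ be the indicator vector of $W$.

**Definition 3.1** (Local sandwich). A *$K$-sandwich of degree $d$ for $f$ at $x$* is a polynomial $u(z)=\sum_{1\le|H|\le d}u_Hz_H$ such that:

- $u_H\ge0$ for all $H$;
- $|f(x\oplus W)-f(x)|\le2u(\mathbf 1_W)$ for all $W\subseteq[N]$;
- $\sum_HK^{-|H|}u_H^2\le1$.

The goal of this section is the following theorem.

**Theorem 3.2** (Sandwiching at a typical point). *Let $f$ be a PTF of degree $d$ on $\{-1,+1\}^N$ and let $0<\epsilon<1$. Then $f$ has a $K(d,N,\epsilon)$-sandwich of degree $d$ at all but an $\epsilon$ fraction of the points.*

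The analytic input is the next statement, which we prove in Section 4.

**Theorem 3.3.** *There is an absolute constant $C_1$ with the following property. For all $d$, $N$ and $0<\delta<1$ there is a rate $q\ge(2d\log(2N)/\delta)^{-C_1}$ such that every polynomial $p$ of degree at most $d$ on $\{-1,+1\}^N$ satisfies*
$$\Pr_{x,\;T\sim q}\Bigg[\sum_{\emptyset\ne H\subseteq T}(\partial_Hp(x))^2>p(x)^2\Bigg]\le\delta.$$

## 3.1 Proof of Theorem 3.2

Theorem 3.3 bounds a sum in probability, while the expectation of that sum may be enormous. The next lemma isolates the terms responsible.

**Lemma 3.4** (Head and tail). *Let $c_H\ge0$ for $1\le|H|\le d$, let $0<q\le1$, and suppose that $\Pr_{T\sim q}[\sum_{H\subseteq T}c_H>1]\le1/2$. Then there is a family $\mathcal G$ of nonempty sets of size at most $d$ such that*
$$\sum_{G\in\mathcal G}(q/d^2)^{|G|}\le14\qquad\text{and}\qquad\sum_{H\in\mathcal T}c_Hq^{|H|}\le7,$$
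*where $\mathcal T$ consists of the sets $H$, $1\le|H|\le d$, that contain no member of $\mathcal G$.*

*Proof.* Choose numbers $0\le a_H\le c_H$ to maximize $\mu:=\sum_Ha_Hq^{|H|}$, subject to
$$\sum_{H\supseteq G}a_Hq^{|H|-|G|}\le d^{-|G|}\qquad\text{for all }1\le|G|\le d.\tag{2}$$
Let $\mathcal G$ consist of the sets $G$ for which (2) is an equality. If $H\in\mathcal T$ then $a_H=c_H$, since otherwise $a_H$ could be increased. The tail sum is therefore at most $\mu$.

To bound $\mu$, let $Y=\sum_{H\subseteq T}a_H$ with $T\sim q$, so that $\mathbf E[Y]=\mu$. Disjoint pairs $H,H'$ contribute nothing to the variance. Grouping the other pairs by $G=H\cap H'$ and using (2), we get
$$\mathrm{Var}[Y]\le\sum_Ha_Hq^{|H|}\sum_{\emptyset\ne G\subseteq H}\ \sum_{H'\supseteq G}a_{H'}q^{|H'|-|G|}\le\mu\big((1+1/d)^d-1\big)\le2\mu.$$
If $\mu>7$, Chebyshev's inequality gives $\Pr[Y\le1]\le2\mu/(\mu-1)^2<1/2$. This contradicts the hypothesis, since $a_H\le c_H$. Hence $\mu\le7$.

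Finally, equality in (2) for $G\in\mathcal G$ yields
$$\sum_{G\in\mathcal G}(q/d^2)^{|G|}=\sum_{G\in\mathcal G}d^{-|G|}\sum_{H\supseteq G}a_Hq^{|H|}\le\mu\big((1+1/d)^d-1\big)\le14.\qquad\square$$

*Proof of Theorem 3.2.* Write $f=\mathrm{sign}(p)$. After adding a small positive constant to $p$, we may assume that it has no zeros on the cube. Apply Theorem 3.3 with $\delta=\epsilon/2$. By Markov's inequality, for all but an $\epsilon$ fraction of the points $x$, the numbers
$$c_H:=\big(\partial_Hp(x)/p(x)\big)^2$$
satisfy the hypothesis of Lemma 3.4. Fix such an $x$, take $\mathcal G$ and $\mathcal T$ from the lemma, and define
$$u(z):=\sum_{G\in\mathcal G}z_G+\sum_{H\in\mathcal T}2^{|H|}\sqrt{c_H}\,z_H.$$

The coefficients are nonnegative. For the second condition of Definition 3.1, we must show that $f(x\oplus W)\ne f(x)$ implies $u(\mathbf 1_W)\ge1$.

**Case 1:** $W$ contains a member of $\mathcal G$. Then the first sum is at least 1.

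**Case 2:** $W$ contains no member of $\mathcal G$. Then every nonempty $H\subseteq W$ of size at most $d$ lies in $\mathcal T$. By (1),
$$|p(x)|\le|p(x\oplus W)-p(x)|\le|p(x)|\,u(\mathbf 1_W),$$
where the first inequality holds because the sign changes.

For the third condition, note that $\mathcal G$ and $\mathcal T$ are disjoint. When $C_0$ is large enough we have $K=K(d,N,\epsilon)\ge84d^2/q$, and so
$$\sum_HK^{-|H|}u_H^2\le\frac1{84}\sum_{G\in\mathcal G}(q/d^2)^{|G|}+\frac1{21}\sum_{H\in\mathcal T}c_Hq^{|H|}\le\frac16+\frac13<1.\qquad\square$$

# 4 Proof of Theorem 3.3

We first pass from stability of signs to stability of values. The observation is that a strict polynomial inequality usually survives averaging over a few random directions. After such averaging, Parseval's identity applies.

**Lemma 4.1.** *Let $P$ be a polynomial map of degree $d$ on $\{-1,+1\}^B$, and let $0<\gamma\le1$. For uniform $x$ and uniform $\beta\in[B]$,*
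$$\Pr\big[\|P(x\oplus\beta)-P(x)\|>\gamma\|P(x)\|\big]\le\frac{48d}{\gamma^2B^{1/4}}.$$

*Proof.* The bound is trivial for $B<16$. Otherwise let $L=\lfloor B^{1/4}\rfloor\le B/2$, and choose distinct coordinates $\beta,\beta_1,\dots,\beta_L$ uniformly at random. Define polynomials of degree at most $2d$ by
$$Q_0(x)=\|P(x\oplus\beta)-P(x)\|^2-\gamma^2\|P(x)\|^2,\qquad Q_j(x)=\frac{Q_{j-1}(x)+Q_{j-1}(x\oplus\beta_j)}2.$$
We want to bound $\Pr[Q_0(x)>0]$.

Suppose that $Q_{j-1}(x)>0$ and $Q_j(x)\le0$. Then flipping $\beta_j$ changes $\mathrm{sign}(-Q_{j-1})$ at $x$. Given the earlier choices, which determine $Q_{j-1}$, the coordinate $\beta_j$ is uniform among $B-j\ge B/2$ coordinates. By Theorem 2.1 this event has probability at most $32d/\sqrt B$. Summing over $j$,
$$\Pr[Q_0(x)>0]\le\Pr[Q_L(x)>0]+\frac{32d}{B^{1/4}}.\tag{3}$$

Now condition on the set $J=\{\beta,\beta_1,\dots,\beta_L\}$ and on the coordinates of $x$ outside $J$. This fixes a subcube, and $\beta$ is still uniform in $J$. For $y$ uniform on the subcube, put
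$$\nu^2=\mathbf E\|P(y)\|^2,\qquad\Delta_i^2=\mathbf E\|P(y\oplus i)-P(y)\|^2\quad(i\in J).$$
Since $P$ has degree at most $d$, Parseval's identity gives $\sum_{i\in J}\Delta_i^2\le4d\nu^2$.

Let $\nu_0$ be the root mean square of $\|P\|$ on the half of the subcube where $y_\beta=x_\beta$, and let $\nu_1$ be the same quantity on the other half. The value $Q_L(x)$ is the average of $Q_0$ over the first half, so it equals $\Delta_\beta^2-\gamma^2\nu_0^2$. If it is positive, then $\nu_0<\Delta_\beta/\gamma$ and $\nu_1\le\nu_0+\Delta_\beta<2\Delta_\beta/\gamma$. It follows that $\Delta_\beta^2>\gamma^2\nu^2/4$.

At most $16d/\gamma^2$ elements of $J$ satisfy this last inequality, and $|J|\ge B^{1/4}$. Hence $\Pr[Q_L(x)>0]\le16d/(\gamma^2B^{1/4})$. Combining this with (3) proves the lemma. □

The passage from one coordinate to noise is Peres's random partition argument [Per04], which was applied to PTFs in [DRST14, HKM14].

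**Corollary 4.2.** *Let $P$ be a polynomial map of degree $d$ on any cube, let $B$ be a positive integer, and let $0<\gamma\le1$. Then*
$$\Pr_{x,\;W\sim1/B}\big[\|P(x\oplus W)-P(x)\|>\gamma\|P(x)\|\big]\le\frac{48d}{\gamma^2B^{1/4}}.$$

*Proof.* Give each coordinate $i$ an independent uniform label $b(i)\in[B]$, and choose $x'$ uniformly. The map $\sigma\mapsto P((x'_i\sigma_{b(i)})_i)$ has degree at most $d$ on $\{-1,+1\}^B$. Apply Lemma 4.1 to it and average over $b$ and $x'$. The point $(x'_i\sigma_{b(i)})_i$ is uniform and independent of $(b,\beta)$, and flipping $\sigma_\beta$ flips the set $b^{-1}(\beta)\sim1/B$. □

Next we bound the gradient. By Corollary 4.2, noise inside a random set barely changes either the value of $p$ or its gradient on that set. A large gradient would then force the level sets of $p$ to have larger influences than Corollary 2.2 allows.

**Lemma 4.3.** *There is an absolute constant $C_2$ with the following property. Let $P$ be a polynomial map of degree $d$ on $\{-1,+1\}^N$, let $0<\gamma,\delta\le1$, and let $B\ge(2d\log(2N)/(\gamma\delta))^{C_2}$ be an integer. Then*
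$$\Pr_{x,\;T\sim1/B}\big[\|\nabla_TP(x)\|>\gamma\|P(x)\|\big]\le\delta.$$

*Proof.* We begin with a scalar polynomial $p$. Set
$$D=\big\lceil(12288\,d/\delta)^4\big\rceil,\qquad\rho=\frac2D,\qquad\eta=\frac{\gamma\rho}{32d\sqrt{1+\ln N}}.$$
Given $x$ and $T$, form $W$ by keeping each element of $T$ independently with probability $\rho$. Obtain $y$ from $x$ by resampling the coordinates in $W$ uniformly. Consider the events
$$E_1:\ \|\nabla_Tp(y)-\nabla_Tp(x)\|>\tfrac14\|\nabla_Tp(x)\|,\qquad E_2:\ |p(y)-p(x)|>\eta|p(x)|.$$

Given $T$, each of its coordinates is flipped independently with probability $1/D$. Apply Corollary 4.2 to $\nabla_Tp$, with $T$ and the coordinates outside $T$ fixed. This gives $\Pr[E_1]\le768d/D^{1/4}\le\delta/16$.

Without conditioning on $T$, each coordinate is flipped independently with probability $1/(BD)$. So Corollary 4.2 also gives $\Pr[E_2]\le48d/(\eta^2B^{1/4})$. This is at most $\rho\delta/32$ when $C_2$ is large enough.

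Call $(x,T)$ *good* if $\Pr[E_1\mid x,T]\le1/8$ and $\Pr[E_2\mid x,T]\le\rho/16$. By Markov's inequality, $(x,T)$ is good with probability at least $1-\delta$. Fix a good pair and put $a=\nabla_Tp(x)$. We show that $\|a\|\le\gamma|p(x)|$.

Let $I$ be the closed interval with center $p(x)$ and radius $\eta|p(x)|$. Let $\phi(y)$ be the point of $I$ nearest to $p(y)$. We estimate
$$R:=\mathbf E_{W,y}\sum_{i\in W}|a_i|\,|\partial_i\phi(y)|$$
in two ways.

**Lower bound.** For $i\in T$ let $b_i=\Pr[|\partial_ip(y)|<|a_i|/2]$. When $E_1$ does not occur, the coordinates with $|\partial_ip(y)|<|a_i|/2$ carry at most a quarter of $\|a\|^2$. Therefore
$$\sum_{i\in T}a_i^2b_i\le\Big(\frac18+\frac14\Big)\|a\|^2.$$

Condition on $i\in W$. This does not affect the probability $b_i$, because $\partial_ip(y)$ does not depend on $y_i$. The conditional probability that $p(y)\notin I$ is at most $1/16$. The same bound holds for $p(y\oplus i)$, since $y\oplus i$ and $y$ have the same conditional distribution. When both values lie in $I$ we have $\partial_i\phi(y)=\partial_ip(y)$. Thus
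$$R\ge\sum_{i\in T}\rho\cdot\frac{a_i^2}2\Big(\frac78-b_i\Big)\ge\frac\rho4\|a\|^2.\tag{4}$$

**Upper bound.** Fix $W$, so that $y$ is uniform on a subcube. For real $\tau$, let $f_\tau$ be the restriction of $\mathrm{sign}(p-\tau)$ to this subcube. For $i\in W$, the quantity $2|\partial_i\phi(y)|$ is the length of the set of $\tau\in I$ with $f_\tau(y)\ne f_\tau(y\oplus i)$. By Cauchy–Schwarz and Corollary 2.2,
$$\mathbf E_y\sum_{i\in W}|a_i|\,|\partial_i\phi(y)|=\frac12\int_I\sum_{i\in W}|a_i|\,\mathrm{Inf}_i(f_\tau)\,d\tau\le\eta|p(x)|\cdot\|a\|\cdot8d\sqrt{1+\ln N}.$$
By the choice of $\eta$, this shows that $R\le\frac\rho4\gamma|p(x)|\,\|a\|$. Comparison with (4) proves the scalar case.

For a polynomial map $P$, let $p=g\cdot P$, where $g$ is a standard Gaussian vector. Fix $(x,T)$ with $\|\nabla_TP(x)\|>\gamma\|P(x)\|$. The variable $Y=\|\nabla_Tp(x)\|^2$ is a positive semidefinite quadratic form in $g$. Its mean is $\|\nabla_TP(x)\|^2$, and $\mathbf E[Y^2]\le3\mathbf E[Y]^2$. By Paley–Zygmund, $Y\ge\mathbf E[Y]/2$ with probability at least $1/12$. By Chebyshev, $|p(x)|>5\|P(x)\|$ with probability at most $1/25$.

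So with probability at least $1/12-1/25>1/25$ over $g$ we have $\|\nabla_Tp(x)\|>(\gamma/8)|p(x)|$. The scalar case with parameters $\gamma/8$ and $\delta/25$ now gives the lemma, after increasing $C_2$. □

Because Lemma 4.3 holds for maps with any number of components, it can be iterated.

*Proof of Theorem 3.3.* Let $L=2d^2$. Let $B$ be the smallest integer allowed by Lemma 4.3 for the parameters $\gamma=1/(2\sqrt L)$ and $\delta/(2L)$. Choose $T_1,\dots,T_L\sim1/B$ independently. Their union $T$ has rate $q=1-(1-1/B)^L\ge1/B$, which is as large as the theorem requires.

Define polynomial maps of degree $d$ by
$$P_0=p,\qquad P_j=(P_{j-1},\nabla_{T_j}P_{j-1}).$$
The set $T_j$ is independent of $P_{j-1}$. By Lemma 4.3 and a union bound, with probability at least $1-\delta/2$ we have $\|P_j(x)\|^2\le(1+\frac1{4L})\|P_{j-1}(x)\|^2$ for every $j$. In that case
$$\|P_L(x)\|^2\le\tfrac32\,p(x)^2.\tag{5}$$

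Give each $i\in T$ a label chosen uniformly from $\{j:i\in T_j\}$. Given $x$ and $T$, the labels are independent and uniform in $[L]$. If the elements of $H\subseteq T$ have distinct labels, then $\partial_Hp$ appears as a component of $P_L$, and different sets $H$ give different components. For $|H|\le d$, a label is repeated with probability at most $d^2/(2L)=1/4$.

Let $Z=\sum_{\emptyset\ne H\subseteq T}(\partial_Hp(x))^2$. By Markov's inequality, with conditional probability at least $1/2$ the sets with distinct labels contribute at least $Z/2$ to this sum. Then $\|P_L(x)\|^2\ge p(x)^2+Z/2$, which violates (5) if $Z>p(x)^2$. Hence $\Pr[Z>p(x)^2]\le2\cdot\delta/2=\delta$. □

# 5 Lower bounds for planted problems

We now take expectations of the polynomials from Theorem 3.2.

## 5.1 Proof of Theorem 1.3

Fix a point $x$ at which $f$ has a $K$-sandwich $u$ of degree $d$. If $f(x\oplus W)\ne f(x)$ for some $W\subseteq F$, then $u(\mathbf 1_F)\ge u(\mathbf 1_W)\ge1$, because the coefficients of $u$ are nonnegative. The probability of this event over $F$ is therefore at most
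$$\mathbf E[u(\mathbf 1_F)]=\sum_{1\le|H|\le d}u_H\Pr[H\subseteq F]\le\Bigg(\sum_{1\le|H|\le d}K^{|H|}\Pr[H\subseteq F]^2\Bigg)^{1/2},$$
by Cauchy–Schwarz and the norm bound in Definition 3.1. By Theorem 3.2, the remaining points $x$ have total probability at most $\epsilon$. □

## 5.2 Proof of the main theorem

Let $F$ be the set of pairs inside $S$. A sample from $\mathcal P_k$ is obtained from a uniform $x$ by altering coordinates in $F$. Put $K=K(d,N,\epsilon/2)$. By Theorem 1.3 it suffices to show that
$$A^2:=\sum_{1\le|H|\le d}K^{|H|}\Pr[H\subseteq F]^2\le\epsilon^2/4.$$

We treat both assertions of Theorem 1.2 together, taking vertex 1 as the prescribed vertex. View $H$ as a set of edges, and let $v$ be the number of vertices other than 1 that it touches. Then $1\le v\le2d$. With or without conditioning on $1\in S$,
$$\Pr[H\subseteq F]\le(k/n)^v.$$

There are at most $n^v$ choices for these vertices. Together with vertex 1 they span $\binom{v+1}2\le v^2\le4d^2$ pairs. In particular $|H|\le\min(d,v^2)\le v\sqrt d$. It follows that
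$$A^2\le\sum_{v=1}^{2d}\Big(\frac{k^2}n\Big)^v\sum_{1\le j\le v\sqrt d}(4d^2K)^j\le\sum_{v\ge1}\theta^v,\qquad\text{where }\theta:=\frac{k^2}n\,(8d^2K)^{\sqrt d}.$$

Since $2N\le n^2$, we have $8d^2K\le(d\log n/\epsilon)^{O(1)}$. For $C$ large enough, the hypothesis on $k$ gives $\theta\le\epsilon^2/8$. Hence $A^2\le2\theta\le\epsilon^2/4$. □

The proof shows more than Theorem 1.2 states. With probability at least $1-\epsilon$, no way of rewriting the edges inside $S$ changes the value of $f$, even if it is chosen after seeing the graph.

## 5.3 Two consequences

The first consequence concerns tests based on the spectral norm of a matrix built from the graph. It needs no assumption on the tails of that norm.

**Corollary 5.1** (Spectral tests). *Fix $\alpha,\gamma>0$ and let $k\le n^{1/2-\alpha}$. Let $M$ be a symmetric matrix of dimension $m\le n^{O(1)}$ whose entries are polynomials of degree $o(\log n/(\log\log n)^2)$ in the edges. Then for every $\tau>0$,*
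$$\Pr_{\mathcal P_k}\big[\|M\|_{\rm op}\ge(1+\gamma)\tau\big]\le\Pr_{\mathcal U}\big[\|M\|_{\rm op}>\tau\big]+o(1).$$

*Proof.* Choose an integer $\ell=O(\log n)$ with $(1+\gamma)^{2\ell}>m$, and let $p=m\tau^{2\ell}-\mathrm{tr}(M^{2\ell})$. Then $p\ge0$ when $\|M\|_{\rm op}\le\tau$, and $p<0$ when $\|M\|_{\rm op}\ge(1+\gamma)\tau$. The degree of $p$ is $o((\log n/\log\log n)^2)$, so Theorem 1.2 applies with $\epsilon=1/\log n$. □

For weaker signals, the degree bound becomes polynomial in $n$. In the *planted dense subgraph* distribution, pairs inside a random $k$-set $S$ are edges with probability $(1+\lambda)/2$, and all other pairs are edges with probability $1/2$, independently.

**Corollary 5.2** (Dense subgraphs). *There is an absolute constant $c>0$ such that the following holds for each fixed $\alpha>0$. If $0\le\lambda\le n^{-\alpha}\min(1,n/k^2)$, then every PTF of degree at most $n^{c\alpha}$ has advantage $o(1)$ on the planted dense subgraph distribution.*

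*Proof.* Let $F$ contain each pair inside $S$ independently with probability $\lambda$. Setting the coordinates in $F$ to $+1$ produces the planted distribution.

A set $H$ of $j\le d$ edges touching $v\le2j$ vertices satisfies $\Pr[H\subseteq F]\le\lambda^j(k/n)^v$. There are at most $n^v(4d^2)^j$ such sets. Summing over $v$, we bound the sum in Theorem 1.3 by
$$\sum_{j\ge1}2j\,\big(4d^2K\lambda^2\max(1,k^2/n)^2\big)^j\le\sum_{j\ge1}\big(8d^2Kn^{-2\alpha}\big)^j.$$
Take $\epsilon=n^{-c\alpha}$. For small enough $c$ and large $n$ we have $8d^2K\le n^\alpha$, so the sum is $o(1)$. □

For $k\ge\sqrt n$ the condition on $\lambda$ is sharp up to the factor $n^{-\alpha}$, because counting edges succeeds as soon as $\lambda k^2/n\to\infty$.

# 6 Conclusions

For cliques of size $n^{1/2-\Omega(1)}$, the degree at which thresholded polynomials begin to succeed is $(\log n)^{2-o(1)}$, as the low-degree likelihood ratio predicts. Three questions remain.

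The first is whether the factor $(\log\log n)^2$ can be removed. It arises because we pay a polylogarithmic factor for each edge of $H$, even when $H$ is a dense graph on few vertices.

The second concerns cliques close to $\sqrt n$. At degree $O(\log n)$, Theorem 1.2 requires $k\le\sqrt n\cdot\exp(-\Theta(\sqrt{\log n}\,\log\log n))$. We do not know whether the lower bound extends to $k=\sqrt n/\mathrm{polylog}(n)$.

The third concerns signed signals. Theorem 1.3 allows arbitrary values on the planted set, so it cannot exploit cancellation. A version that does would apply to models with dense signals of both signs, such as tensor PCA.
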